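\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
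\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dist}{dist}

\title{A version of Wiener's criterion for hypoelliptic equations\\
driven by fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the probability that the solution of an SDE
driven by fractional Brownian motion with Hurst parameter $H>1/4$ visits a given
Borel set, when the driving vector fields are bracket generating and the drift lies
in their span. The estimate is uniform as the set approaches the starting point. It
gives Wiener's criterion for regular points and identifies the polar sets, in terms
of the capacity attached to the power $1/(2H)$ of H\"ormander's operator. The role of
the strong Markov property is played by a quadratic inequality for the volume swept
out by the flow.
\end{abstract}

\tableofcontents

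\section{Introduction}

Two classical theorems describe the sets that a Brownian path visits. Kakutani's
theorem \cite{Kak44} says that a set is visited with positive probability exactly
when its capacity is positive. Wiener's criterion \cite{Wie24}, read
probabilistically \cite{IM65}, says that a path started at $x$ enters a set
immediately exactly when a certain series diverges, whose terms are the normalised
capacities of the pieces of the set in the dyadic annuli around $x$. Both theorems
survive for the diffusion generated by $\CL=V_0+\frac12\sum_{i=1}^dV_i^2$ when
$V_1,\dots,V_d$ satisfy the bracket condition of H\"ormander \cite{Hor67} and $V_0$
lies in their span. Euclidean balls are then replaced by those of the control
distance $\rho$, see \cite{SC84,NSW85,NS87}.

If the same vector fields are driven by a fractional Brownian motion with Hurst
parameter $H\ne1/2$, the solution $X$ is not Markov and its law is no longer governed
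by $\CL$. Baudoin and Hairer \cite{BH07} proved that, for $H>1/2$, the bracket
condition still produces a smooth density. Their theorem now covers all $H>1/4$
\cite{CF10,HP13,CHLT15}, and Geng, Ouyang and Tindel \cite{GOT22} bounded the density
from below in terms of $\rho$. Less is known about the sets visited by the whole
path. Baudoin, Nualart, Ouyang and Tindel \cite{BNOT16} asked whether they are
characterised by a capacity. For elliptic equations on $\R^n$ they proved that, for
every $\eta>0$ and $0<a<b\le1$,
\begin{equation}\label{e:BNOT}
c\Capa_{n-1/H}(F)\le\P\bigl(X([a,b])\cap F\neq\emptyset\bigr)
\le C\Capa_{n-1/H-\eta}(F)\;,
\end{equation}
where $\Capa_s$ is the Riesz capacity of index $s$. (See \cite{Xia99} for the
Gaussian case.) Geng and Wang \cite{GW25} recently obtained estimates of this type
for hypoelliptic equations, with capacities built from $\rho$. A necessary and
sufficient test such as Wiener's requires the same capacity on both sides, with
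constants that are uniform over all scales. The classical way to obtain this is to
restart the process when it first hits $F$. That is not possible here, since the
future depends on the past, and the past seen from a hitting time is exceptional.

We show that the classical picture nevertheless holds in full. Let $v(x,r)$ be the
volume of the $\rho$-ball of radius $r$ around $x$, set
\[
g(x,r)=\int_0^1\frac{dt}{v(x,r\vee t^H)}\;,
\]
and let $\Capa$ be the capacity for the kernel $g(x,\rho(x,y))$. Our main result,
Theorem~\ref{theo:main}, states that the solution started at $x$ satisfies
\begin{equation}\label{e:intro}
\P\bigl(X((0,1])\cap F\ne\emptyset\bigr)\asymp
1\wedge\sum_k g(x,2^{-k})\Capa\bigl(F\cap\{2^{-k-1}\le\rho(x,\cdot)\le2^{-k}\}\bigr)\;,
\end{equation}
uniformly over all points $x$ and Borel sets $F\not\ni x$ in a bounded region. The
solution enters $F$ immediately if and only if the series diverges
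(Theorem~\ref{theo:wiener}). We know of no earlier test of this kind for $H\neq1/2$,
even when $X$ is the fractional Brownian motion itself. We also obtain
\eqref{e:BNOT} with $\eta=0$, together with its hypoelliptic version. All of this
holds for every $H>1/4$, and at singular points of the distribution as well as at
regular ones. We do not treat drifts that leave the span of $V_1,\dots,V_d$.

These results restore a link between the equation and H\"ormander's operator. The
kernel above is comparable to that of $(1-\CL)^{-1/(2H)}$. For $H>1/2$, the
continuous non-Markov process $X$ therefore hits sets with the same probabilities, up
to constants, as the Markov jump process generated by $-(1-\CL)^{1/(2H)}$.

The main ingredient concerns the expected volume $\sigma(A,\tau)$ of the set of
initial conditions that the flow brings to $A$ before time $\tau$. We prove that it
is subadditive in $\tau$ with a gain that is quadratic in $\sigma$, for an arbitrary
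compact set $A$ of diameter of order $\tau^H$. This is the recursion satisfied by the
conductances of an electrical network on a tree. The passage from such a recursion to
a capacity is an idea from the theory of percolation on trees, due to Lyons
\cite{Lyo92} and Pemantle and Peres \cite{PP95}. Our lower bounds use the second
moment method, as in the work of Benjamini, Pemantle and Peres \cite{BPP95} on Markov
chains.

Section~\ref{sec:prelim} collects the tools that we need. The quadratic inequality is
proved in Section~\ref{sec:sausage}, and the two main theorems in
Section~\ref{sec:main}. Section~\ref{sec:appl} contains the comparison with $\CL$, an
application to boundary behaviour, and two examples.

\section{Fractional Brownian motion, flows and the control distance}\label{sec:prelim}

Let $H\in(1/4,1)$ and let $B$ be a two-sided $d$-dimensional fractional Brownian
motion with $B_0=0$, defined on a complete probability space. We consider on $\R^n$
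the equation
\begin{equation}\label{e:SDE}
X^x_t=x+\int_0^tV_0(X^x_s)\,ds+\sum_{i=1}^d\int_0^tV_i(X^x_s)\,dB^i_s\;,
\end{equation}
under the following standing assumption. For a word $w=(i_1,\dots,i_k)$ with letters
in $\{1,\dots,d\}$ we write $V_w=[V_{i_1},[V_{i_2},\dots,V_{i_k}]\dots]$.

\begin{assumption}\label{ass}
The vector fields $V_1,\dots,V_d$ belong to $C_b^\infty$, the vectors $V_w(x)$ span
$\R^n$ at every point $x$, and $V_0=\sum_{i=1}^da_iV_i$ with $a_i\in C_b^\infty$.
\end{assumption}

This covers the equations without drift of \cite[Section~5]{BH07}, and all uniformly
elliptic equations with coefficients in $C_b^\infty$. Throughout, $K\subset\R^n$ is an
arbitrary compact set, so that each statement may also be applied to a larger one.
Constants $c,C>0$ may depend on $H$, on the $V_i$, on $K$, and on the parameters $M$
and $q$ when these occur. We write $|A|$ for Lebesgue measure.

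\subsection{Rough paths}

Fix $\alpha<H$ so close to $H$ that $\alpha>\max\{1/4,H/2,2H-1\}$, that $p=1/\alpha$
is not an integer, and that $\alpha>1/2$ if $H>1/2$. Fix also $\theta$ with
$H<\theta<\gamma:=2\alpha\wedge1$. We use the same letter for $B$ and for its
canonical rough path lift \cite{CQ02,FV10}. The lift over an interval $I$ is
measurable for the $\sigma$-field $\CF_I$ generated by the increments of $B$ inside
$I$.

For a weakly geometric rough path $\omega$, let $\|\omega\|_I$ be its homogeneous
$\alpha$-H\"older norm on $I$. Let $\CN_I(\omega)\ge1$ be the least number of
intervals into which $I$ can be cut so that $\omega$ has $p$-variation at most $1$ on
each of them. Thus $\CN_I(\omega)\le1+|I|\,\|\omega\|_I^p$. Following Hairer and
Pillai \cite{HP13}, we measure roughness by
\[
L(\omega)=\inf_{s\in[0,1/8]}\ \inf_{\eps\in(0,1/8]}\ \inf_{|e|=1}\ \sup_{0\le u\le\eps}
\frac{|\langle e,\omega_{s+u}-\omega_s\rangle|}{\eps^\theta}\;,\qquad
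\CR(\omega)=1+\|\omega\|_{[0,1]}+\frac1{L(\omega)}\;.
\]
We use the following known facts.

\begin{enumerate}
\item[(a)] The variable $\|B\|_I$ has Gaussian tails \cite[Ch.~15]{FV10}, $\CN_I(B)$
has exponential moments of all orders \cite{CLL13}, and $\CR(B)$ has moments of all
orders (\cite[Section~3]{HP13} and \cite[Section~5]{CHLT15}). The last two papers
allow $u$ to have either sign. Applying their bound at the point $s+\eps/2$ gives our
version.

\item[(b)] For absolutely continuous $h$, the translated rough path, written
$\omega+h$, is well defined, and the canonical lift commutes with translation. On any
interval, its $p$-variation is at most $C$ times the sum of the $p$-variation of
$\omega$ and the total variation of $h$ \cite[Ch.~9]{FV10}. Hence, if
$\int_s^t|h'|\le\lambda(t-s)^\alpha$ for all $s<t$ in $I\subset[0,3]$, then
\begin{equation}\label{e:transl}
\|\omega+h\|_I\le C(\|\omega\|_I+\lambda)\;,\qquad
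\CN_I(\omega+h)\le C(\CN_I(\omega)+\lambda)\;.
\end{equation}
For the second bound, refine an optimal partition until $h$ has variation at most $1$
on each piece, and use the superadditivity of the $p$-th power of the $p$-variation.

\item[(c)] Consider vector fields in a bounded subset of $C_b^\infty$, a bounded time
interval, and drivers of bounded $p$-variation. The solution depends continuously on
the vector fields and on the driver. The flow and its inverse have uniformly bounded
derivatives of every positive order, and their $C^1$ distance to the identity is at
most $C$ times the sum of the $p$-variation and the length of the interval
\cite[Ch.~10--11]{FV10}. If the driver is $\omega+\sum_j\zeta_jh_j$, with $\zeta$ and
the total variations of the $h_j$ bounded, then the derivatives in $\zeta$ are bounded
as well, since $\zeta$ may be regarded as an additional state variable.
\end{enumerate}

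For $r\in(0,1]$, let $\Phi^r_{s,t}(\,\cdot\,;\omega)$ be the flow of
$dx=r^{1/H}V_0(x)\,dt+r\sum_iV_i(x)\,d\omega^i$, and let $\Phi^r_{t,s}$ be its
inverse. We omit $r$ when $r=1$, and $\omega$ when $\omega=B$. If $J=[a,a+\tau]$ and
$r=\tau^H$, then $B^J_t=r^{-1}(B_{a+\tau t}-B_a)$ is a fractional Brownian motion and
\begin{equation}\label{e:scaling}
\Phi_{a+\tau s,\,a+\tau t}(\,\cdot\,;B)=\Phi^r_{s,t}(\,\cdot\,;B^J)\;.
\end{equation}
Applying (c) on each piece of a partition gives, for $s,t\in I\subset[0,3]$ and all
$y\in\R^n$,
\begin{equation}\label{e:jac}
|\Phi^r_{s,t}(y;\omega)-y|+\bigl|\log\det D\Phi^r_{s,t}(y;\omega)\bigr|
\le Cr\,\CN_I(\omega)\;.
\end{equation}
This bound is uniform over bounded families of vector fields.

\subsection{Shifts and conditioning}

A smooth function $h\colon\R\to\R^d$ with compactly supported derivative belongs, up
to an additive constant, to the Cameron--Martin space $\CH$ of $B$, with
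$|h|_\CH^2=c_H\int|\lambda|^{2H-1}|\widehat{h'}(\lambda)|^2\,d\lambda$. Its Wiener
integral $\xi(h)$ satisfies $\E[\xi(h)(B_t-B_s)]=h(t)-h(s)$, and
\begin{equation}\label{e:CM}
\E\,\Psi(B)=\E\bigl[\Psi(B+h)\,e^{-\xi(h)-|h|_\CH^2/2}\bigr]
\end{equation}
for every functional $\Psi\ge0$ of the increments. If $h$ is constant on $I$, then
$\xi(h)$ is independent of $\CF_I$, and \eqref{e:CM} also holds under the Gaussian law
of $B$ conditioned on $\CF_I$. If $h$ is supported in $[0,4]$, then $\xi(h)$ is a
multiple of $\int\langle B_t,(-\Delta)^{H+1/2}h(t)\rangle\,dt$, and
$|(-\Delta)^{H+1/2}h(t)|\le C\|h\|_{C^4}(1+|t|)^{-2-2H}$. In that case
\begin{equation}\label{e:pathwise}
|h|_\CH\le C\|h\|_{C^4}\;,\qquad|\xi(h)|\le C\|h\|_{C^4}\|B\|_*\;,\qquad
\|B\|_*:=\int_\R\frac{|B_t|\,dt}{(1+|t|)^{2+2H}}\;.
\end{equation}

\begin{lemma}\label{lem:pred}
Let $I$ be a compact interval and $m(u)=\E[B_u\mid\CF_I]$. For $u\notin I$ and
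$1\le j\le4$,
\[
|m^{(j)}(u)|\le C\,\|B\|_I\dist(u,I)^{\alpha-j}\;,
\]
where $C$ does not depend on $I$.
\end{lemma}

\begin{proof}
By scaling and time reversal we may take $I=[0,1]$ and $u=1+a$ with $a>0$. Put
$\kappa=H-1/2$. The prediction formula for fractional Brownian motion (see \cite{GN96}
for $H>1/2$ and \cite{SV17} for all $H$) reads
\[
m'(u)=\frac{\sin\pi\kappa}{\pi}\,(ua)^\kappa\int_0^1\varphi(s)\,dB_s\;,\qquad
\varphi(s)=\frac{(s(1-s))^{-\kappa}}{u-s}\;.
\]
Integrate by parts, against $B_s-B_0$ on $[0,1/2]$ and against $B_s-B_1$ on
$[1/2,1]$. Since $0<\alpha-\kappa<1$, there are no boundary terms at $0$ and $1$, and
the integral is at most
\[
C\|B\|_I\Bigl(\frac1u+\int_0^{1/2}\frac{s^{\alpha-\kappa-1}}{a+s}\,ds\Bigr)
\le C\|B\|_I\min\bigl(a^{\alpha-\kappa-1},a^{-1}\bigr)\;.
\]
After multiplication by $(ua)^\kappa$ we get $a^{\alpha-1}$ for $a\le1$, and
$a^{2H-2}\le a^{\alpha-1}$ for $a\ge1$. Each further derivative in $u$ costs a factor
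$C/a$ in these bounds.
\end{proof}

\begin{lemma}\label{lem:cond}
For every $q\ge1$ there is $C$ such that, for every interval $I=[s,t]\subset[0,3]$,
\[
\E\Bigl[\exp\bigl(q\|B\|_{[0,3]}+q\,\CN_{[0,s]}(B)+q\|B\|_*\bigr)\Bigm|\CF_I\Bigr]
\le Ce^{C\|B\|_I}\;.
\]
If $s\ge1$, the same bound holds for $\E[\CR(B)^q\mid\CF_I]$.
\end{lemma}

\begin{proof}
Let $\bar B$ be an independent copy of $B$, and let $m,\bar m$ be the predictors of
$B,\bar B$ from $I$. The process
\begin{equation}\label{e:resample}
\tilde B=\bar B-\bar m+m
\end{equation}
is a fractional Brownian motion. It is independent of $\bar m$ and has the same
increments as $B$ in $I$. Averaging over $\bar B$ therefore computes conditional
expectations given $\CF_I$. Outside $I$, the path $\tilde B$ is the translate of
$\bar B$ by $m-\bar m$. By Lemma~\ref{lem:pred} we may apply \eqref{e:transl} on both
sides of $I$ with $\lambda=C(\|B\|_I+\|\bar B\|_I)$, and we also have
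$\|m-\bar m\|_*\le C\lambda$. Hence
\[
\|\tilde B\|_{[0,3]}+\|\tilde B\|_*\le C\bigl(\|\bar B\|_{[0,3]}+\|\bar B\|_*+\|B\|_I\bigr)\;,
\qquad\CN_{[0,s]}(\tilde B)\le C\bigl(\CN_{[0,3]}(\bar B)+\lambda\bigr)\;.
\]
The first claim follows from (a) and Fernique's theorem. If $s\ge1$, then $m-\bar m$
is $C\lambda$-Lipschitz on $[0,1/4]$. It reduces the oscillations in the definition of
$L(\bar B)$ by at most one half at scales below
$\eps_1=\frac18\wedge(L(\bar B)/2C\lambda)^{1/(1-\theta)}$. Thus
$L(\tilde B)\ge L(\bar B)\eps_1^\theta/2$, and the second claim follows from (a).
\end{proof}

\subsection{Balls and capacity}

The control distance $\rho(x,y)$ is the infimum of $\int_0^1|h'|$ over the absolutely
continuous paths $h$ such that $\dot z=\sum_{i\ge1}V_i(z)\dot h^i$ leads from $x$ to
$y$. By Chow's theorem it is finite and continuous. We write $U(x,r)$ for the
\emph{closed} $\rho$-ball, which is compact, and $v(x,r)=|U(x,r)|$. The function $1/v$
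is lower semicontinuous. Let $\D$ be the open Euclidean unit ball. We use the scaling
theorem of Nagel, Stein and Wainger \cite{NSW85} in the form given by Street
\cite{Str11}.

\begin{theorem}\label{theo:NSW}
There are $r_0,\eps_0\in(0,1]$ and an integer $N$ such that, for $x\in K$ and
$0<R\le r_0$, there is a smooth embedding $\psi\colon\D\to\R^n$ with $\psi(0)=x$ and
with the following properties, uniformly in $x$ and $R$.
\begin{enumerate}
\item $U(x,\eps_0R)\subset\psi(\frac14\D)$, $\psi(\D)\subset U(x,R/\eps_0)$, and
$|\det D\psi|\asymp v(x,R)$.
\item The map $\psi$ and the vector fields $Y_i=\psi^*(RV_i)$ are bounded in every
$C^k(\D)$.
\item $\max_{|w|\le N}|\langle e,Y_w(z)\rangle|\ge c$ for all $z\in\D$ and all unit
vectors $e$.
\end{enumerate}
Moreover, $v(x,2r)\le Cv(x,r)$ for $x\in K$ and $r$ in any bounded set.
\end{theorem}

The first inclusion in 1 is a consequence of 2, and the bound on $Y_0$ follows from
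the others by Assumption~\ref{ass}. We call $\psi$ the \emph{chart at $x$ of size
$R$}. We multiply the $Y_i$ by a fixed cutoff function equal to $1$ on $\frac12\D$, so
that they range over a relatively compact subset of $C_b^\infty(\R^n)$. In the chart,
and as long as the solution stays in $\frac12\D$, the equation for $\Phi^r$ reads
\begin{equation}\label{e:chart}
dz=\frac{r^{1/H}}R\,Y_0(z)\,dt+\frac rR\sum_{i=1}^dY_i(z)\,d\omega^i\;.
\end{equation}
By (c), there is $C_0\ge1$ with the following property. If $I\subset[0,3]$ and
$R\ge C_0r(1+\|\omega\|_I)$, then a solution of \eqref{e:chart} that passes through
$0$ at some time in $I$ stays in $\frac12\D$ throughout $I$. Therefore, for $y\in K$
and $s,t\in I$,
\begin{equation}\label{e:displ}
\rho\bigl(y,\Phi^r_{s,t}(y;\omega)\bigr)\wedge1\le Cr(1+\|\omega\|_I)\;,
\end{equation}
the bound being trivial if the required size exceeds $r_0$. When $\|\omega\|_I\le M$,
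the minimum with $1$ can be dropped at the cost of a constant depending on $M$, since
the solution then stays in a compact set by \eqref{e:jac}.

\begin{definition}
For $T\in(0,1]$ we set
\[
g_T(x,r)=\int_0^T\frac{dt}{v(x,r\vee t^H)}\;,\qquad G_T(x,y)=g_T(x,\rho(x,y))\;,
\]
and we omit $T$ when $T=1$. The energy of a measure is
$\CE(\mu)=\iint G\,d\mu\,d\mu$. The capacity of a Borel set $F$ is
$\Capa(F)=\sup_\mu1/\CE(\mu)$, the supremum being over probability measures with
compact support in $F$.
\end{definition}

By doubling, $g_T(x,r)\asymp g_T(y,r')$ uniformly in $T$ whenever $r'\asymp r$ and
$\rho(x,y)\le Cr$. Capacity is countably subadditive, since for a probability measure
carried by a disjoint union of sets $F_k$ one has
$\CE(\mu)\ge\sum_k\mu(F_k)^2/\Capa(F_k)\ge1/\sum_k\Capa(F_k)$. In the elliptic case
$v(x,r)\asymp r^n$, and $\Capa$ is comparable on $K$ to the capacity $\Capa_{n-1/H}$
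of \eqref{e:BNOT}.

\section{A quadratic inequality for the volume swept out by the flow}\label{sec:sausage}

For a compact set $A$ and an interval $I=[s,t]$, define the compact set
\[
S^r_I(A;\omega)=\bigl\{y\in\R^n:\ \Phi^r_{s,u}(y;\omega)\in A\text{ for some }u\in I\bigr\}\;,
\]
and put $\sigma(A,\tau)=\E|S_{[0,\tau]}(A)|$. For Brownian motion this is the expected
volume of the Wiener sausage. The function $\sigma$ is increasing in both variables
and subadditive in $A$. The set $S^r_I(A)$ is $\CF_I$-measurable, and
$\E|S^r_I(A)|=\sigma(A,r^{1/H}|I|)$ by \eqref{e:scaling}.

Our aim is Proposition~\ref{prop:main}. The first step shows that paths which hit $A$
are not much rougher than typical paths, however small or irregular $A$ may be.

\begin{lemma}\label{lem:bias}
For every $q\ge1$ there is $C$ such that, for every compact set $A\subset\R^n$ and
every $\tau\in(0,1]$, with $r=\tau^H$,
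\[
\E\bigl[\,|S^r_{[0,1]}(A)|\,e^{q\|B\|_{[0,1]}}\bigr]\le C\,\sigma(A,\tau)\;.
\]
\end{lemma}

\begin{proof}
Call the left hand side $\sigma_q(\tau)$. By \eqref{e:jac} and (a), it is bounded in
$\tau$ for fixed $A$. Cut $[0,1]$ into $b$ intervals $I=[s_I,s_I+1/b]$. Since
$S^r_{[0,1]}(A)=\bigcup_I\Phi^r_{s_I,0}(S^r_I(A))$, the bound \eqref{e:jac} gives
\[
|S^r_{[0,1]}(A)|\le\sum_Ie^{C\CN_{[0,s_I]}(B)}\,|S^r_I(A)|\;.
\]
Condition the term indexed by $I$ on $\CF_I$. By Lemma~\ref{lem:cond}, there is $C_1$
independent of $b$ such that
\[
\E\bigl[\,|S^r_{[0,1]}(A)|\,e^{2q\|B\|_{[0,1]}}\bigr]
\le C_1\sum_I\E\bigl[\,|S^r_I(A)|\,e^{C_1\|B\|_I}\bigr]\;.
\]
Now $\|B\|_I=b^{\alpha-H}\|B^I\|_{[0,1]}$. If we fix $b$ so large that
$C_1b^{\alpha-H}\le q$, the right hand side is at most $C_1b\,\sigma_q(\tau/b)$. The
inequality $z\le\lambda+z^2/\lambda$, with $z=e^{q\|B\|_{[0,1]}}$ and
$\lambda=2C_1b$, then yields
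\[
\sigma_q(\tau)\le\lambda\,\sigma(A,\tau)+\tfrac12\,\sigma_q(\tau/b)\;.
\]
Since $\sigma(A,\cdot)$ is increasing and $\sigma_q$ is bounded, iteration gives
$\sigma_q(\tau)\le2\lambda\,\sigma(A,\tau)$.
\end{proof}

The bracket condition enters through the next lemma. It says that a random shift of
bounded cost spreads the solution over a whole ball, at every scale.

\begin{lemma}\label{lem:control}
Let $M\ge1$. There are $c,C>0$ and, for each $r\in(0,1]$, a probability measure $\pi$
on smooth paths $k$ that are supported in $[0,3]$, are constant on $[1,2]$ and satisfy
$\|k\|_{C^4}\le C$, such that
\[
\pi\bigl\{k:\ \Phi^r_{0,1}(y;\omega+k)\in E\bigr\}\ge\frac{c\,|E|}{v(y,r)}
\]
whenever $y\in K$, $\|\omega\|_{[0,1]}\le M$ and $E\subset U(y,Mr)$ is a Borel set.
\end{lemma}

\begin{proof}
We start with a statement at unit scale. Let $O\subset\R^n$ be open and connected, let
$O_1\subset O$ be compact, and let $Y=(Y_0,\dots,Y_d)$ range over a compact subset of
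$C_b^\infty$, with $Y_1,\dots,Y_d$ bracket generating on $O$. Consider on $[0,1]$ the
equation
\[
dz=\eps\,Y_0(z)\,dt+\sum_{i=1}^dY_i(z)\,d(\eta+h)^i\;,\qquad z_0=a\in O_1\;,
\]
where $\eta$ is a rough path and $\eps\ge0$. We claim that there are $c>0$ and a
probability measure $\pi_0$, carried by a $C^4$-bounded set of smooth paths $h$ with
$h(0)=0$ and $h'$ supported in $(0,1)$, such that
\begin{equation}\label{e:unit}
\pi_0\{h:\ z\text{ stays in }O\text{ and }z_1\in E\}\ge c\,|E|\;,\qquad E\subset O_1\;,
\end{equation}
for all $Y$ and $a$, as soon as $\eps+\|\eta\|_{[0,1]}\le c$.

Fix $Y$ and $a,b\in O_1$, and take first $\eps=0$, $\eta=0$. The points $a$ and $b$
are joined inside $O$ by a horizontal path at which the end-point map is a submersion.
Indeed, arbitrarily short paths with this property exist, the property persists when
a path is prolonged, and Chow's theorem allows us to prolong up to $b$
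\cite[Ch.~1]{Rif14}. By density of smooth controls, we find $h_0,\dots,h_n$ of the
required kind such that, for $h=h_0+\sum_j\zeta_jh_j$ with $|\zeta|\le1$, the solution
stays in $O$, and $\zeta\mapsto z_1$ is a diffeomorphism onto a neighbourhood of $b$.
If $(Y,a)$ is perturbed slightly and $\eps,\eta$ are small, then by (c) the new map is
uniformly close to the old one and has a bounded Lipschitz constant. By degree theory
its image contains a fixed neighbourhood of $b$. Since the map is Lipschitz, every
subset $E$ of that neighbourhood has a preimage of measure at least $c|E|$. Finitely
many such neighbourhoods cover the compact set of triples $(Y,a,b)$. The average of
the corresponding uniform measures in $\zeta$ satisfies \eqref{e:unit}.

We now prove the lemma, using shifts that are constant on $[\delta,2]$ for a small
$\delta$. The event in question is then $\Phi^r_{0,\delta}(y;\omega+k)\in E'$, where
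$E'=\Phi^r_{1,\delta}(E;\omega)$. By \eqref{e:jac} and \eqref{e:displ} we have
$|E'|\ge c|E|$ and $E'\subset U(y,M_1r)$, with $c$ and $M_1\ge1$ independent of
$\delta$. Let $R=M_1r/\eps_0$.

If $R\le r_0$, we use the chart at $y$ of size $R$, with $O=\frac12\D$ and $O_1$ the
closure of $\frac14\D$, and we set $k(t)=(R/r)\,h(t/\delta)$ for $t\le2$. Here $h$ is
extended by constants outside $[0,1]$. After a linear change of time,
\eqref{e:chart} on $[0,\delta]$ becomes the equation above with $\eps\le\delta$ and
$\|\eta\|_{[0,1]}\le M\delta^\alpha$. For small $\delta$, \eqref{e:unit} bounds the
probability from below by $c|\psi^{-1}(E')|\ge c|E|/v(y,r)$.

If $R>r_0$, then $r$ and $v(y,r)$ are bounded from below. We apply \eqref{e:unit} to
the original vector fields, with $O=\R^n$, with $O_1$ containing $U(y,M_1)$ for all
$y\in K$, and with $k(t)=r^{-1}h(t/\delta)$. In both cases, a fixed cutoff brings $k$
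back to zero during $[2,3]$.
\end{proof}

We record a consequence which, for $V_0=0$ and small times, is a result of
\cite{GOT22}.

\begin{corollary}\label{cor:lower}
For $M\ge1$, $x\in K$, $t\in(0,1]$ and Borel sets $E\subset U(x,Mt^H)$, one has
$\P(X_t^x\in E)\ge c|E|/v(x,t^H)$.
\end{corollary}

\begin{proof}
Increase $M$ so that the event $\{\|B\|_{[0,1]}+\|B\|_*\le M\}$ has probability at
least $1/2$. With $r=t^H$, apply \eqref{e:CM} to $\one_E(\Phi^r_{0,1}(x))$ and $h=k$,
and integrate against $\pi$. On the event above, the exponential weight is bounded
from below by \eqref{e:pathwise}, and Lemma~\ref{lem:control} applies.
\end{proof}

\begin{proposition}\label{prop:main}
Let $M\ge1$. There are $c,C>0$ such that, for $z\in K$, $\tau\in(0,1]$, $r=\tau^H$ and
every compact set $A\subset U(z,Mr)$,
\begin{equation}\label{e:quad}
\sigma(A,3\tau)+c\,\frac{\sigma(A,\tau)^2}{v(z,r)}\le3(1+Cr)\,\sigma(A,\tau)\;.
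\end{equation}
\end{proposition}

\begin{proof}
Write $\sigma=\sigma(A,\tau)$, $I_j=[j-1,j]$ and
$S_j=\Phi^r_{j-1,0}(S^r_{I_j}(A))$. The set $S^r_{[0,3]}(A)$ is the union of $S_1$,
$S_2$ and $S_3$, so that
\[
\sigma(A,3\tau)+\E|S_1\cap S_3|\le\sum_{j=1}^3\E|S_j|\;.
\]
By \eqref{e:jac} and the inequality $e^{ru}\le1+re^u$, we have
$|S_j|\le(1+re^{C\CN_{[0,j-1]}(B)})\,|S^r_{I_j}(A)|$. Conditioning on $\CF_{I_j}$ and
using Lemmas~\ref{lem:cond} and~\ref{lem:bias}, we get $\E|S_j|\le(1+Cr)\sigma$. It
remains to show that
\begin{equation}\label{e:overlap}
\E|S_1\cap S_3|\ge c\,\sigma^2/v(z,r)\;.
\end{equation}
We make the noises on $I_1$ and $I_3$ independent by a first shift, and then connect
the two visits to $A$ by a second shift acting on $I_2$.

Let $\bar B$, $m$, $\bar m$ and $\tilde B$ be as in \eqref{e:resample}, with $I=I_1$.
Consider the independent events
\[
\CG=\{\|B\|_{I_1}\le M_0\}\;,\qquad
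\bar\CG=\{\|\bar B\|_{[0,3]}+\|\bar B\|_*\le M_0\}\;.
\]
By Lemmas~\ref{lem:cond} and~\ref{lem:bias} and Markov's inequality, we can fix $M_0$,
independently of $A$ and $\tau$, so that
\begin{equation}\label{e:half}
\E\bigl[\,|S^r_{I_1}(A;B)|\,\one_\CG\bigr]\ge\sigma/2\;,\qquad
\E\bigl[\,|S^r_{I_3}(A;\bar B)|\,\one_{\bar\CG}\bigr]\ge\sigma/2\;.
\end{equation}
Let $\chi$ be a smooth function supported in $[3/2,4]$ and equal to $1$ on $I_3$. Put
$h_0=\chi\,(\bar m-m)$ and $\omega=\tilde B+h_0$. Then $\omega=B$ on $I_1$ and
$\omega=\bar B$ on $I_3$. On $\CG\cap\bar\CG$, Lemma~\ref{lem:pred} and
\eqref{e:transl} bound $\|h_0\|_{C^4}$, $\|\tilde B\|_*$ and $\|\omega\|_{[0,3]}$ by a
constant $M_1$. By \eqref{e:displ}, the sets
\[
E_1=\Phi^r_{0,1}\bigl(S^r_{I_1}(A;B);B\bigr)\;,\qquad E_3=S^r_{I_3}(A;\bar B)
\]
then lie in $U(z,M_2r)$ for some constant $M_2\ge M_1$.

Take $\pi$ from Lemma~\ref{lem:control}, for the constant $2M_2$ and for a compact set
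containing all the balls $U(z,M_2)$, $z\in K$. Let $\Psi$ be the functional of the
driver given by $|S_1\cap S_3|$. The shift $k(\cdot-1)$ does not change the increments
in $I_1$ or in $I_3$. Transporting $S_1\cap S_3$ to time $1$ and using \eqref{e:jac},
we obtain on $\CG\cap\bar\CG$
\begin{align}
\int\Psi\bigl(\omega+k(\cdot-1)\bigr)\,\pi(dk)
&\ge c\int_{E_1}\pi\bigl\{k:\ \Phi^r_{1,2}(y;\omega+k(\cdot-1))\in E_3\bigr\}\,dy\notag\\
&\ge\frac c{v(z,r)}\,|S^r_{I_1}(A;B)|\,|S^r_{I_3}(A;\bar B)|\;.\label{e:product}
\end{align}

The function $h=h_0+k(\cdot-1)$ vanishes on $I_1$. For fixed $k$ it is determined by
the restriction of $\tilde B$ to $I_1$ and by $\bar m$, which is independent of
$\tilde B$. We may therefore apply \eqref{e:CM} to $\tilde B$ conditionally on these
two variables. On $\CG\cap\bar\CG$ the exponential weight is bounded from below by
\eqref{e:pathwise}, so that
\[
\E|S_1\cap S_3|=\E\,\Psi(\tilde B)
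\ge c\,\E\bigl[\Psi(\omega+k(\cdot-1))\,\one_{\CG\cap\bar\CG}\bigr]\;.
\]
Integrate against $\pi$ and insert \eqref{e:product}. The independence of $B$ and
$\bar B$, together with \eqref{e:half}, gives \eqref{e:overlap}.
\end{proof}

We now iterate \eqref{e:quad} along a tree, in the manner of \cite{Lyo92,PP95}.

\begin{corollary}\label{cor:cap}
For every nonempty compact set $F\subset K$ and every $\tau\in(0,1]$, with $r=\tau^H$,
\begin{equation}\label{e:cap}
\frac1{\Capa(F)}\le C\Bigl(\frac\tau{\sigma(F,\tau)}+\sup_{y\in F}g(y,r)\Bigr)\;.
\end{equation}
In particular, if $x\in K$ and $F\subset U(x,Mr)$, then
\begin{equation}\label{e:cap2}
1\wedge\frac{g(x,r)\,\sigma(F,\tau)}\tau\le C\,g(x,r)\Capa(F)\;.
\end{equation}
\end{corollary}

\begin{proof}
We may assume that $\sigma(F,\tau)>0$. Let $\tau_k=3^{-k}\tau$ and $r_k=\tau_k^H$, and
let $Q_k$ be a maximal $r_k$-separated subset of $F$. We regard the $Q_k$ as the levels
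of a forest, by giving each point of $Q_{k+1}$ a parent in $Q_k$ at distance at most
$r_k$. Fix a depth $m$ and discard the vertices with no descendant at level $m$. For
$z\in Q_k$ with $k\le m$, let $A_z$ be the union of the balls $U(y,r_m)$ over the
descendants $y\in Q_m$ of $z$. Then $A_z\subset U(z,C_1r_k)$ with
$C_1=(1-3^{-H})^{-1}$. Define the positive numbers
\[
u_z=\frac{\sigma(A_z,\tau_k)}{\tau_k}\;,\qquad a_z=\frac{\tau_k}{v(z,r_k)}\;,
\]
and, for $k<m$, let $s_z$ be the sum of $u_y$ over the children $y$ of $z$.

Apply Proposition~\ref{prop:main} to $A_z$ at time $\tau_{k+1}$. It shows first that
$\sigma(A_z,\tau_k)\le C\sigma(A_z,\tau_{k+1})\le Cv(z,r_k)$, so that $a_zu_z\le C$.
With the subadditivity of $\sigma$ in the set, it then gives
$u_z(1+ca_zu_z)\le(1+Cr_k)s_z$. Hence, with a smaller $c$,
\begin{equation}\label{e:rec}
\frac1{s_z}\le(1+Cr_k)\Bigl(\frac1{u_z}-c\,a_z\Bigr)\;.
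\end{equation}

Distribute a unit mass over $Q_0$ in proportion to the $u_z$, and split the mass
$\mu_z$ of each vertex among its children $y$ in proportion to the $u_y$. Put
$e_k=\sum_{z\in Q_k}\mu_z^2/u_z$. The sets $A_z$ with $z\in Q_0$ cover $F$, so that
$e_0=1/\sum_{z\in Q_0}u_z\le\tau/\sigma(F,\tau)$. By \eqref{e:rec},
\[
e_{k+1}=\sum_{z\in Q_k}\frac{\mu_z^2}{s_z}
\le(1+Cr_k)\Bigl(e_k-c\sum_{z\in Q_k}a_z\mu_z^2\Bigr)\;.
\]
The product of the factors $1+Cr_k$ is bounded, and telescoping gives
\[
\sum_{k<m}\ \sum_{z\in Q_k}a_z\mu_z^2\le\frac{C\tau}{\sigma(F,\tau)}\;.
\]

Let $\mu^m=\sum_{y\in Q_m}\mu_y\delta_y$, and consider the lower semicontinuous kernels
\[
\Gamma_k(y,y')=\frac{\tau_k}{v(y,r_k)}\,\one_{\rho(y,y')<r_k}\;.
\]
Two points of $Q_m$ at distance less than $r_k$ have ancestors in $Q_k$ at distance at
most $(2C_1+1)r_k$. By doubling, each $z\in Q_k$ has a bounded number of such
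neighbours $z'$, and $a_{z'}\asymp a_z$. Since $2\mu_z\mu_{z'}\le\mu_z^2+\mu_{z'}^2$,
it follows that $\iint\Gamma_k\,d\mu^m\,d\mu^m\le C\sum_{z\in Q_k}a_z\mu_z^2$. Any weak
limit point $\mu$ of the $\mu^m$ is thus a probability measure on $F$ with
\[
\sum_{k\ge0}\iint\Gamma_k\,d\mu\,d\mu\le\frac{C\tau}{\sigma(F,\tau)}\;.
\]
Finally, cutting the integral that defines $G$ at the times $\tau_k$ and using doubling
gives $G(y,y')\le g(y,r)+C\sum_k\Gamma_k(y,y')$. This proves \eqref{e:cap}, and
\eqref{e:cap2} follows because $g(y,r)\asymp g(x,r)$ on $U(x,Mr)$.
\end{proof}

\section{Hitting probabilities and Wiener's criterion under H\"ormander's condition}
\label{sec:main}

For $k\in\mathbb Z$, let $\An_k(x)=\{y:2^{-k-1}\le\rho(x,y)\le2^{-k}\}$. For a Borel
set $F$ we define
\[
W(x,F)=\sum_{k\in\mathbb Z}g(x,2^{-k})\Capa\bigl(F\cap\An_k(x)\bigr)\;,\qquad
T^x_F=\inf\{t>0:X^x_t\in F\}\;.
\]
We can now state our two main results.

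\begin{theorem}\label{theo:main}
Let $H\in(1/4,1)$, let Assumption~\ref{ass} hold, and let $K$ be compact. There is a
constant $C$ such that, for every $x\in K$ and every Borel set
$F\subset K\setminus\{x\}$,
\begin{equation}\label{e:main}
C^{-1}\bigl(1\wedge W(x,F)\bigr)\le\P\bigl(X^x((0,1])\cap F\neq\emptyset\bigr)
\le C\bigl(1\wedge W(x,F)\bigr)\;.
\end{equation}
Moreover, for $0<a<b\le1$ there is $C$ such that, for every $x\in K$ and every Borel
set $F\subset K$,
\begin{equation}\label{e:kakutani}
C^{-1}\Capa(F)\le\P\bigl(X^x([a,b])\cap F\ne\emptyset\bigr)\le C\Capa(F)\;.
\end{equation}
\end{theorem}

\begin{theorem}\label{theo:wiener}
Under the same assumptions, let $x\in\R^n$ and let $F\subset\R^n$ be a Borel set. Then
$T_F^x=0$ almost surely if
\begin{equation}\label{e:wiener}
\sum_{k\ge0}g(x,2^{-k})\Capa\bigl(F\cap\An_k(x)\bigr)=\infty\;,
\end{equation}
or if $x\in F$ and $G(x,x)<\infty$. In all other cases, $T_F^x>0$ almost surely.
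\end{theorem}

\begin{remark}
A longer time horizon amounts to rescaling the vector fields, which changes $\Capa$ on
$K$ by a bounded factor. By \eqref{e:kakutani}, a Borel set is therefore almost surely
avoided at all positive times if and only if its capacity is zero.
\end{remark}

Section~\ref{sec:sausage} dealt with initial conditions distributed according to
Lebesgue measure. To pass to a fixed initial condition, we need an upper bound on the
density that keeps track of the noise. Its proof combines the roughness argument of
\cite{HP13}, which descends from Norris' lemma and its version in \cite{BH07}, with a
finite-dimensional change of variables as in the stratification method of
\cite{DLS98}. For an interval $J$, let $\CH_J$ be the set of smooth $h$ with $h'$
supported in $J$ and $|h|_\CH\le1$.

\begin{lemma}\label{lem:dens}
Let $J=[s,s+\tau]$ with $\tau\in(0,1]$, let $r=\tau^H$ and let $x\in K$. There is a
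countable convex combination $\Lambda$ of variables $e^{\xi(h)}$ with $h\in\CH_J$ such
that the random function
\[
\Theta_J(x,y)=\frac C{v(x,r)}\,\CR(B^J)^C\,e^{C\CN_{[0,1]}(B^J)}\,\Lambda\,
\one_{\rho(x,y)\wedge1\le Cr\CR(B^J)}
\]
has the following property. If $\Psi\ge0$ satisfies $\Psi(y,B+h)\le3\Psi(y,B)$ for all
$y\in\R^n$ and $h\in\CH_J$, then
\[
\E\,\Psi\bigl(\Phi_{s,s+\tau}(x),B\bigr)\le\E\int_{\R^n}\Theta_J(x,y)\,\Psi(y,B)\,dy\;.
\]
\end{lemma}

\begin{proof}
By \eqref{e:scaling} we may take $J=[0,1]$ and consider
$X(\omega)=\Phi^r_{0,1}(x;\omega)$. Fix $\ell\in\{1,2,4,\dots\}$ and let
$\Omega_\ell=\{\omega:\ell\le\CR(\omega)<2\ell\}$.

\smallskip\noindent\textit{Step 1: coordinates.}
Let $R=2C_0\ell r$. If $R\le r_0$, let $z$ solve \eqref{e:chart} with $z_0=0$, in the
chart $\psi$ at $x$ of size $R$. If $R>r_0$, so that $r\ge c/\ell$, let $\psi$ be the
identity and $z_t=\Phi^r_{0,t}(x;\omega)$. In both cases $z$ solves an equation
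$dz=Z_0(z)\,dt+\sum_iZ_i(z)\,d\omega^i$ whose coefficients lie in a fixed bounded
subset of $C_b^\infty$ and satisfy
\begin{equation}\label{e:quantH}
\max_{|w|\le N}|\langle e,Z_w(z_0)\rangle|\ge c\,\ell^{-N}\;,\qquad|e|=1\;.
\end{equation}
In both cases, we have on $\Omega_\ell$
\begin{equation}\label{e:both}
X=\psi(z_1)\;,\qquad|\det D\psi(z_1)|\ge c\,v(x,r)\;,\qquad\rho(x,X)\wedge1\le C\ell r\;.
\end{equation}

\smallskip\noindent\textit{Step 2: non-degeneracy.}
Let $\omega\in\Omega_\ell$ and $t_0=\frac18(2\ell)^{-p}$, so that $\omega$ has
$p$-variation at most $1$ on $[0,t_0]$. On this interval the Jacobian $\mathbf J_t$ of
$z_t$ with respect to $z_0$ is bounded, and so is its inverse. Fix a unit vector $e$
and put $f_w(t)=\langle e,\mathbf J_t^{-1}Z_w(z_t)\rangle$. The chain rule and the
Euler estimate \cite[Ch.~10]{FV10} give, for $u<t$ in $[0,t_0]$ and $|w|\le N$,
\[
\Bigl|f_w(t)-f_w(u)-\sum_{i=1}^df_{iw}(u)\,(\omega^i_t-\omega^i_u)\Bigr|
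\le C\ell^2(t-u)^\gamma\;.
\]
Suppose that $|f_{iw}(u)|\ge\lambda$ for some $i$ and some $u\le t_0/2$. Since
$L(\omega)\ge1/(2\ell)$, for each $\eps\le t_0/2$ there is $t\in[u,u+\eps]$ with
\[
|f_w(t)-f_w(u)|\ge\frac{\lambda\eps^\theta}{2\ell}-C\ell^2\eps^\gamma\;.
\]
With $\eps=(c\lambda\ell^{-3})^{1/(\gamma-\theta)}\wedge(t_0/2N)$, one of $|f_w(t)|$
and $|f_w(u)|$ is at least $\lambda\eps^\theta/(8\ell)$. Starting from
\eqref{e:quantH} at time $0$, we remove the letters one at a time. We end up with an
index $i$ and a time $u\le t_0/2$ such that $|f_i(u)|\ge\lambda_\ell:=c\,\ell^{-C}$.

\smallskip\noindent\textit{Step 3: finitely many directions.}
Let $\varphi$ be a smooth nondecreasing function going from $0$ to $1$, with
$\varphi'$ supported in $(0,1)$. Let $\delta=(c\lambda_\ell/\ell)^p\wedge(t_0/2)$ and
consider the directions $h(t)=\varphi(t/\delta-j)\,e_i$, where $e_i$ is a basis vector
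of $\R^d$ and $j$ is an integer with $0\le j\delta\le t_0/2$. The derivative of
$z_{t_0}$ in such a direction is
\[
\mathbf J_{t_0}\int\mathbf J_t^{-1}Z_i(z_t)\,d\varphi(t/\delta-j)\;.
\]
Since $f_i$ has $\alpha$-H\"older constant at most $C\ell$, Step~2 shows that each unit
vector has a scalar product of modulus at least $c\lambda_\ell$ with one of these
derivatives. We choose $n$ of them successively, each at distance at least
$c\lambda_\ell$ from the span of the previous ones. This gives a tuple
$\mathbf h=(h_1,\dots,h_n)$ such that the map
\begin{equation}\label{e:map}
\zeta\longmapsto z_{t_0}(\omega+\zeta\cdot\mathbf h)
\end{equation}
has a Jacobian determinant of modulus at least $(c\lambda_\ell)^n$ at $\zeta=0$. Let
$\Omega_{\ell,\mathbf h}$ be the set of $\omega\in\Omega_\ell$ for which this holds. At
most $C\ell^C$ such sets cover $\Omega_\ell$.

By (c), the first and second derivatives of \eqref{e:map} are bounded for
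$|\zeta|\le1$. We can therefore choose a cube $Q=[-\eps_\ell,\eps_\ell]^n$ with
$\eps_\ell=c\,\ell^{-C}$ such that, for $\omega\in\Omega_{\ell,\mathbf h}$, the map
\eqref{e:map} is injective on $2Q$ and its Jacobian determinant there has modulus at
least $c\lambda_\ell^n$. We also arrange that, for $\zeta\in Q$, the function
$\zeta\cdot\mathbf h$ belongs to $\CH_J$ and has Lipschitz constant at most $1/\ell$.

\smallskip\noindent\textit{Step 4: change of variables.}
Apply \eqref{e:CM} with $h=\zeta\cdot\mathbf h$ and average over $\zeta\in Q$. The
exponential weight is at most $2^n\Lambda_{\ell,\mathbf h}$, where
$\Lambda_{\ell,\mathbf h}$ is the mean of $e^{\xi(\zeta\cdot\mathbf h)}$ over the
vertices of $Q$. Hence
\[
\E\bigl[\one_{\Omega_{\ell,\mathbf h}}(B)\,\Psi(X(B),B)\bigr]
\le\frac C{|Q|}\,\E\Bigl[\Lambda_{\ell,\mathbf h}\int_Q
\one_{\Omega_{\ell,\mathbf h}}(B+\zeta\cdot\mathbf h)\,
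\Psi\bigl(X(B+\zeta\cdot\mathbf h),B\bigr)\,d\zeta\Bigr]\;.
\]
Suppose that $B+\zeta_0\cdot\mathbf h\in\Omega_{\ell,\mathbf h}$ for some
$\zeta_0\in Q$. Then $\CR(B)\ge c\ell$, by \eqref{e:transl} and because the shift
changes $L$ by at most $1/\ell$. Moreover, Step~3 applies on $\zeta_0+2Q\supset Q$. The
flow of the $Z_i$ from $t_0$ to $1$ does not depend on $\zeta$, and its Jacobian
determinant is at least $e^{-C\CN_{[0,1]}(B)}$. By \eqref{e:both}, the change of
variables $y=X(B+\zeta\cdot\mathbf h)$ bounds the integral over $Q$ by
\[
\one_{\CR(B)\ge c\ell}\ \frac{C\ell^C\,e^{C\CN_{[0,1]}(B)}}{v(x,r)}
\int_{\rho(x,y)\wedge1\le C\ell r}\Psi(y,B)\,dy\;.
\]
Let $\Lambda_\ell$ be the mean of the $\Lambda_{\ell,\mathbf h}$ over $\mathbf h$, and
let $\Lambda=\sum_\ell\Lambda_\ell/(2\ell)$. Summing over $\mathbf h$ and $\ell$ gives
the claim.
\end{proof}

\begin{corollary}\label{cor:upper}
Let $x\in K$.
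\begin{enumerate}
\item For $T\in(0,1]$ and $f\ge0$ supported in $K$,
\begin{equation}\label{e:second}
\E\Bigl(\int_0^Tf(X_t^x)\,dt\Bigr)^2\le C\iint G_T(x,y)\,G_T(y,z)\,f(y)f(z)\,dy\,dz\;.
\end{equation}
\item For $q\ge1$, $0<\tau\le t\le1$ and compact $F\subset K$,
\begin{equation}\label{e:interval}
\P\bigl(X^x([t,t+\tau])\cap F\ne\emptyset\bigr)
\le C\Bigl(1\wedge\frac{t^H}{\rho(x,F)}\Bigr)^q\,\frac{\sigma(F,\tau)}{v(x,t^H)}\;.
\end{equation}
\end{enumerate}
\end{corollary}

\begin{proof}
By (a), the indicator function in $\Theta_J$ is nonzero with a probability that decays
faster than any power of $\rho(x,y)/|J|^H$. Doubling then gives, for $x,y\in K$,
\begin{equation}\label{e:ThetaL2}
\|\Theta_J(x,y)\|_{L^2}\le\frac C{v(x,\rho(x,y)\vee|J|^H)}\;.
\end{equation}
Let $0<s<t\le1$. Apply Lemma~\ref{lem:dens} on $[0,s]$ with
$\Psi(y,B)=f(y)f(\Phi_{s,t}(y))$. Then, for fixed $y\in K$, apply it on $[s,t]$ with
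$\Psi(z,B)=\Theta_{[0,s]}(x,y)f(z)$. The second application is legitimate because a
shift in $\CH_{[s,t]}$ affects $\Theta_{[0,s]}$ only through $\Lambda$, and it changes
each of the Wiener integrals in $\Lambda$ by at most $1<\log3$. We obtain
\[
\E\bigl[f(X^x_s)f(X^x_t)\bigr]
\le\iint\E\bigl[\Theta_{[0,s]}(x,y)\,\Theta_{[s,t]}(y,z)\bigr]f(y)f(z)\,dy\,dz\;.
\]
The Cauchy--Schwarz inequality, \eqref{e:ThetaL2} and integration over $s$ and $t$ give
\eqref{e:second}. (See \cite{GW25} for related bounds on joint densities.)

For the second claim, let $J=[0,t]$, $I=[t,t+\tau]$ and $\lambda=\|B^I\|_{[0,1]}$. The
event in question is $\{X_t^x\in S_I(F)\}$, and we apply Lemma~\ref{lem:dens} to
$\Psi(y,B)=\one_{S_I(F)}(y)$. If $y\in S_I(F)$ and $\Theta_J(x,y)\neq0$, then
$\rho(x,F)\wedge1\le Ct^H(\CR(B^J)+\lambda)$ by \eqref{e:displ}. The probability is
therefore at most
\[
\frac C{v(x,t^H)}\Bigl(1\wedge\frac{t^H}{\rho(x,F)}\Bigr)^q\,
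\E\Bigl[\bigl(\CR(B^J)+\lambda\bigr)^Ce^{C\CN_{[0,1]}(B^J)}\Lambda\,|S_I(F)|\Bigr]\;.
\]
We condition on $\CF_I$, of which $\Lambda$ is independent. Lemma~\ref{lem:cond}
applies to $B^J$ and to the interval $[1,1+\tau/t]$, on which $B^J$ has norm
$(\tau/t)^{H-\alpha}\lambda\le\lambda$. By H\"older's inequality the last expectation
is at most $C\,\E[e^{C\lambda}|S_I(F)|]$, which is at most $C\sigma(F,\tau)$ by
Lemma~\ref{lem:bias}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
It suffices to treat compact sets. Indeed, $\Capa(F)$ and $W(x,F)$ are suprema over
compact subsets of $F$ by definition. So are the hitting probabilities, by the
measurable section theorem and the inner regularity of the law of the selected point.

\smallskip\noindent\textit{Upper bounds.}
Let $r\le1$ and $\tau=r^{1/H}$, and suppose first that $r\le\rho(x,y)\le Mr$ for all
$y\in F$. We apply \eqref{e:interval} to the intervals $[j\tau,(j+1)\tau]$ with
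$1\le j\le1/\tau$. Their total contribution is at most
\begin{equation}\label{e:late}
C\sum_{1\le j\le1/\tau}\frac{\sigma(F,\tau)}{v(x,(j\tau)^H)}
\le\frac{C\,g(x,r)\,\sigma(F,\tau)}\tau\;.
\end{equation}
The intervals $[2^{-i}\tau,2^{-i+1}\tau]$ with $i\ge1$ contribute at most
$C\sum_i2^{-iHq}\sigma(F,\tau)/v(x,2^{-iH}r)$. If $q$ is large, doubling bounds this by
a multiple of the term $j=1$ in \eqref{e:late}. Since a probability is at most $1$, it
follows from \eqref{e:cap2} that
\begin{equation}\label{e:annulus}
\P\bigl(X^x((0,1])\cap F\ne\emptyset\bigr)\le C\,g(x,r)\Capa(F)\;.
\end{equation}
For a general $F$ we apply this to each nonempty set $F\cap\An_k(x)$, with
$r=1\wedge2^{-k-1}$, and sum over $k$. This gives the upper bound in \eqref{e:main}.

Covering $[a,b]$ by intervals of length $a$ and using \eqref{e:interval}, we see that
the probability in \eqref{e:kakutani} is at most $C(1\wedge\sigma(F,a))$. By
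\eqref{e:cap}, this is at most $C\Capa(F)$.

\smallskip\noindent\textit{Lower bounds.}
With Theorem~\ref{theo:wiener} in mind, we work with a horizon $T\in(0,1]$ and with a
set $F\subset U(x,MT^H)$, where $M\ge1$. All constants will be independent of $T$. For
a finite measure $\mu$ on $F$ and $\eps\le T^H$, put
\[
f_\eps(y)=\int\frac{\one_{U(y_0,\eps)}(y)}{v(y_0,\eps)}\,\mu(dy_0)\;,\qquad
N_\eps=\int_0^Tf_\eps(X^x_t)\,dt\;.
\]
For $y$ in the support of $f_\eps$, the time $t_*=(\rho(x,y)/4M)^{1/H}$ is at most
$T/2$. The integrand defining $G_T(x,y)$ is constant on $(0,2t_*]$, so at least half of
that integral comes from $[t_*,T]$. Corollary~\ref{cor:lower}, with the constant $4M$,
applies at those times and gives
\begin{equation}\label{e:first}
\E N_\eps\ge c\int G_T(x,y)f_\eps(y)\,dy\;.
\end{equation}

For the second moment we use that, for $y_0,z_0\in K$ and $y\in U(y_0,\eps)$,
\begin{equation}\label{e:average}
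\frac1{v(z_0,\eps)}\int_{U(z_0,\eps)}G_T(y,z)\,dz\le C\,G_T(y_0,z_0)\;.
\end{equation}
If $\rho(y_0,z_0)\ge4\eps$, this follows from doubling. Otherwise
$U(z_0,\eps)\subset U(y,6\eps)$. For $t^H\le\eps$, a dyadic decomposition shows that
$1/v(y,\rho(y,\cdot)\vee t^H)$ has integral at most $C(1+\log(\eps/t^H))$ over that
ball. For $t^H>\eps$ we bound the same function by $1/v(y,t^H)$. After integration in
$t$, the left hand side of \eqref{e:average} is at most
$Cg_T(y,\eps)\le CG_T(y_0,z_0)$, as claimed. Inserting \eqref{e:average} twice into
\eqref{e:second} yields
\begin{equation}\label{e:second2}
\E N_\eps^2\le C\iint G_T(x,y)\,G_T(y,z)\,\mu(dy)\,\mu(dz)\;.
\end{equation}

Write $g_k=g_T(x,2^{-k})$ and $m_k=\Capa(F\cap\An_k(x))$. Take finitely many indices
$k$ with $m_k>0$, all of the same parity. For each of them choose a probability measure
$\mu_k$ on $F\cap\An_k(x)$ with $\CE(\mu_k)\le2/m_k$. Let $\mu=\sum_km_k\mu_k$ and
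$\Sigma=\sum_kg_km_k$. For small $\eps$, \eqref{e:first} gives $\E N_\eps\ge c\Sigma$.
In \eqref{e:second2}, the pair of indices $(k,k)$ contributes at most $Cg_km_k$, since
$G_T\le G$. If $y\in\An_j(x)$ and $z\in\An_k(x)$ with $|j-k|\ge2$, then
$\rho(y,z)\asymp2^{-(j\wedge k)}$, so that
$G_T(x,y)G_T(y,z)\le Cg_jg_{j\wedge k}\le Cg_jg_k$. Hence
$\E N_\eps^2\le C(\Sigma+\Sigma^2)$ and
\[
\P(N_\eps>0)\ge\frac{(\E N_\eps)^2}{\E N_\eps^2}\ge c\,(1\wedge\Sigma)\;.
\]
On the event $N_\eps>0$ the path comes within distance $\eps$ of the support of $\mu$,
which is compact and does not contain $x$. We let $\eps\to0$, and then choose the
better parity and let the set of indices grow. This gives
\begin{equation}\label{e:lowerT}
\P\bigl(X^x((0,T])\cap F\ne\emptyset\bigr)
\ge c\Bigl(1\wedge\sum_kg_T(x,2^{-k})\Capa(F\cap\An_k(x))\Bigr)\;.
\end{equation}
With $T=1$ and $M$ larger than the $\rho$-diameter of $K$, this is the lower bound in
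\eqref{e:main}.

For \eqref{e:kakutani}, let $\mu$ be a probability measure on $F$ and integrate
$f_\eps(X_t^x)$ over $[a,b]$ only. The first moment is at least $c$ by
Corollary~\ref{cor:lower}. In the proof of \eqref{e:second}, the factor
$\|\Theta_{[0,s]}(x,y)\|_{L^2}$ is bounded for $s\ge a$. By \eqref{e:average}, the
second moment is therefore at most $C\CE(\mu)$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:wiener}]
By its Volterra representation (see \cite[Section~2]{BH07}), $(B_t)_{t\ge0}$ can be
realised as a process adapted to a Brownian filtration. Blumenthal's law shows that
$\P(T_F^x=0)$ is $0$ or $1$. We take $K=U(x,1)$.

Suppose that \eqref{e:wiener} holds. The integrand defining $g$ is nonincreasing in
$t$, so $g_T\ge Tg$. Applying \eqref{e:lowerT} with $M=1$ to compact subsets of
$F\cap U(x,T^H)$, we get $\P(T_F^x\le T)\ge c$ for every $T$. Hence $T_F^x=0$ almost
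surely.

Suppose next that $x\in F$ and $G(x,x)<\infty$. Given $T$, choose $t_1>0$ such that
$[t_1,T]$ carries half of the integral defining $G_T(x,x)$. Take $\mu=\delta_x$. For
small $\eps$, the variable $\int_{t_1}^Tf_\eps(X^x_t)\,dt$ has mean at least
$cG_T(x,x)$ by Corollary~\ref{cor:lower}, and second moment at most $CG_T(x,x)^2$ by
\eqref{e:second2}. The path thus returns to $x$ during $[t_1,T]$ with probability at
least $c$, uniformly in $T$. Again $T_F^x=0$ almost surely.

In the remaining case the series converges. By \eqref{e:annulus}, extended to Borel
sets, and by the Borel--Cantelli lemma, $X^x((0,1])$ almost surely meets only finitely
many of the sets $F\cap\An_k(x)$ with $k\ge0$. By continuity it avoids
$F\setminus\{x\}$ for a positive time. If $x\in F$, then $\Capa(\{x\})=1/G(x,x)=0$, and
\eqref{e:kakutani} shows that the path does not return to $x$ during $(0,1]$.
\end{proof}

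\section{Comparison with H\"ormander's operator and boundary behaviour}\label{sec:appl}

We first identify the kernel $G$. Let $\CL=V_0+\frac12\sum_iV_i^2$, let $p_s(x,y)$ be
the transition density of the diffusion that it generates, and put $\beta=1/(2H)$. The
kernel of $(1-\CL)^{-\beta}$ is
\[
G^\CL(x,y)=\frac1{\Gamma(\beta)}\int_0^\infty s^{\beta-1}e^{-s}p_s(x,y)\,ds\;.
\]
For $H>1/2$, this is the Green function of the Feller process $Y$ with generator
$-(1-\CL)^\beta$. That process is obtained by killing the diffusion at rate one and
running it along an independent $\beta$-stable subordinator.

\begin{proposition}\label{prop:markov}
For every $H\in(1/4,1)$ one has $G^\CL(x,y)\asymp G(x,y)$, for $x\in K$ and almost
every $y\in K$. If $H>1/2$, then
\[
\P\bigl(X^x((0,1])\cap F\ne\emptyset\bigr)\asymp\P_x\bigl(Y_t\in F\text{ for some }t>0\bigr)\;,
\]
uniformly over $x\in K$ and Borel sets $F\subset K\setminus\{x\}$.
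\end{proposition}

\begin{proof}
Corollary~\ref{cor:lower}, Lemma~\ref{lem:dens} and \eqref{e:ThetaL2}, applied with
Hurst parameter $1/2$, give the classical bounds
\[
\frac{c\,\one_{\rho(x,y)\le M\sqrt s}}{v(x,\sqrt s)}\le p_s(x,y)
\le\frac C{v(x,\rho(x,y)\vee\sqrt s)}\;,\qquad s\le1\;.
\]
For $s\ge1$ and $y\in K$ the density is uniformly bounded, since it solves a
hypoelliptic equation in $(s,y)$ and has mass one at each time. The substitution
$t=s^\beta$ turns $\sqrt s$ into $t^H$. Arguing as for \eqref{e:first}, we obtain
$G^\CL\asymp G$.

It remains to check that $Y$ satisfies \eqref{e:main}, and we may take $F$ compact. By
the Markov property, $\int_0^\infty f_\eps(Y_t)\,dt$ satisfies \eqref{e:first} and
\eqref{e:second2} with $T=1$. The lower bound follows as before, the limit $\eps\to0$
being justified by quasi-left-continuity. For the upper bound, let $\nu$ be the hitting
distribution of $F_k=F\cap\An_k(x)$. The strong Markov property gives
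$\int G^\CL(z,y)\,\nu(dz)\le G^\CL(x,y)$ for almost every $y$. Thus
$\int G(z,y)\,\nu(dz)\le Cg(x,2^{-k})$ for almost every $y$ near $F_k$, and hence for
every $y\in F_k$ by lower semicontinuity. Integration against $\nu$ gives
$\CE(\nu)\le Cg(x,2^{-k})\,\nu(F_k)$. Therefore
$\nu(F_k)\le Cg(x,2^{-k})\Capa(F_k)$, and we sum over $k$.
\end{proof}

Wiener's series was introduced to decide whether the solution of a Dirichlet problem
attains its boundary value at $x$. In probabilistic terms, the question is whether a
path started in the domain, close to $x$, leaves the domain quickly. The same test
answers it in our setting.

\begin{proposition}\label{prop:boundary}
Let $F$ be closed and let $x\in\partial F$. Then $T_F^y\to0$ in probability as $y\to x$
with $y\notin F$ if and only if \eqref{e:wiener} holds or $G(x,x)<\infty$.
\end{proposition}

\begin{proof}
Suppose that one of the two conditions holds, and let $t_2,\eta\in(0,1)$. By
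Theorem~\ref{theo:wiener} there is $t_1\in(0,t_2)$ such that
$\P(X^x_{t_1}\in S)>1-\eta$, where $S=S_{[t_1,t_2]}(F\cap U(x,1))$. It suffices to show
that $y\mapsto\P(X^y_{t_1}\in S)$ is continuous. Put $\Psi_j(z,B)=(1-j\dist(z,S))_+$.
The functions $y\mapsto\E\,\Psi_j(X^y_{t_1},B)$ are continuous. By
Lemma~\ref{lem:dens}, they differ from $\P(X^y_{t_1}\in S)$ by at most
$C(t_1)\,\|\int(\Psi_j-\one_S)\,dz\|_{L^2}$, uniformly for $y$ near $x$. This tends to
zero by dominated convergence.

Suppose now that neither condition holds. Then $\Capa(\{x\})=0$, and
\[
W_\eta:=\sum_{k:\,2^{-k-1}\le\eta}g(x,2^{-k})\Capa(F\cap\An_k(x))
\]
tends to zero with $\eta$. Let $4\eps<\eta<1$ and $y\in U(x,\eps)$. Applying
\eqref{e:annulus} with starting point $y$ to the sets $F\cap\An_k(x)$ with
$2^{-k}>4\eps$, we see that $X^y$ visits $F\cap U(x,\eta)\setminus U(x,4\eps)$ before
time $1$ with probability at most $CW_\eta$.

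Next, let $F'=F\cap U(x,4\eps)$ and $\tau=\eps^{1/H}$, and choose $y$ uniformly in
$U(x,\eps)$. The probability of visiting $F'$ during $[0,\tau]$ is at most
$\sigma(F',\tau)/v(x,\eps)$ by the definition of $\sigma$. The probability of visiting
it during $[\tau,1]$ is bounded as in \eqref{e:late}. By \eqref{e:cap2} and the
subadditivity of capacity, the probability of a visit during $[0,1]$ is at most
$Cg(x,\eps)\Capa(F')\le CW_\eta$.

Fix $\eta$ small. For every $\eps<\eta/4$ there is then a point $y\in U(x,\eps)$ such
that $X^y([0,1])$ avoids $F\cap U(x,\eta)$ with probability at least $1/2$. Such a
point is not in $F$. On this event, $T_F^y$ is at least the minimum of $1$ and of the
exit time from $U(x,\eta)$. By \eqref{e:displ}, it does not tend to zero in
probability.
\end{proof}

\begin{example}[Lebesgue's thorn]
Consider an elliptic equation with $n>1+1/H$, and the set
$F=\{(s,y)\in(0,1]\times\R^{n-1}:|y|\le s\varphi(s)\}$, where $0<\varphi\le1$ is
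nondecreasing. A tube of length $r$ and radius $\eps r$ has capacity comparable to
$r^{n-1/H}\eps^{n-1-1/H}$. The uniform measure gives the lower bound, and cutting the
tube into about $1/\eps$ pieces gives the upper bound. Hence the solution started at
the origin enters $F$ immediately if and only if
\[
\int_0^1\varphi(s)^{\,n-1-1/H}\,\frac{ds}s=\infty\;.
\]
For $n=4$, $H>1/3$ and $\varphi(s)=1/\log(e/s)$, this happens exactly when $H\le1/2$.
\end{example}

\begin{example}[The Heisenberg group]
Suppose that $n=3$, $d=2$ and that $V_1$, $V_2$, $[V_1,V_2]$ are everywhere linearly
independent. Then $v(x,r)\asymp r^4$ and $G(x,y)\asymp\rho(x,y)^{1/H-4}$ on compact
sets. On a short integral curve of $V_1$, the distance $\rho$ is comparable to arc
length. Such a curve is therefore polar if and only if $4-1/H\ge1$, that is, if and
only if $H\ge1/3$. The value $H=1/3$ cannot be decided by bounds with a loss in the
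index of the capacity.
\end{example}

\begin{thebibliography}{BNOT16}

\bibitem[BH07]{BH07} F.~Baudoin and M.~Hairer. A version of H\"ormander's theorem for
the fractional Brownian motion. \emph{Probab. Theory Related Fields} 139 (2007),
373--395.

\bibitem[BNOT16]{BNOT16} F.~Baudoin, E.~Nualart, C.~Ouyang and S.~Tindel. On
probability laws of solutions to differential systems driven by a fractional Brownian
motion. \emph{Ann. Probab.} 44 (2016), 2554--2590.

\bibitem[BPP95]{BPP95} I.~Benjamini, R.~Pemantle and Y.~Peres. Martin capacity for
Markov chains. \emph{Ann. Probab.} 23 (1995), 1332--1346.

\bibitem[CF10]{CF10} T.~Cass and P.~Friz. Densities for rough differential equations
under H\"ormander's condition. \emph{Ann. of Math.} 171 (2010), 2115--2141.

\bibitem[CHLT15]{CHLT15} T.~Cass, M.~Hairer, C.~Litterer and S.~Tindel. Smoothness of
the density for solutions to Gaussian rough differential equations. \emph{Ann. Probab.}
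43 (2015), 188--239.

\bibitem[CLL13]{CLL13} T.~Cass, C.~Litterer and T.~Lyons. Integrability and tail
estimates for Gaussian rough differential equations. \emph{Ann. Probab.} 41 (2013),
3026--3050.

\bibitem[CQ02]{CQ02} L.~Coutin and Z.~Qian. Stochastic analysis, rough path analysis
and fractional Brownian motions. \emph{Probab. Theory Related Fields} 122 (2002),
108--140.

\bibitem[DLS98]{DLS98} Yu.~A.~Davydov, M.~A.~Lifshits and N.~V.~Smorodina. \emph{Local
Properties of Distributions of Stochastic Functionals}. American Mathematical Society,
1998.

\bibitem[FV10]{FV10} P.~Friz and N.~Victoir. \emph{Multidimensional Stochastic
Processes as Rough Paths}. Cambridge University Press, 2010.

\bibitem[GN96]{GN96} G.~Gripenberg and I.~Norros. On the prediction of fractional
Brownian motion. \emph{J. Appl. Probab.} 33 (1996), 400--410.

\bibitem[GOT22]{GOT22} X.~Geng, C.~Ouyang and S.~Tindel. Precise local estimates for
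differential equations driven by fractional Brownian motion: hypoelliptic case.
\emph{Ann. Probab.} 50 (2022), 649--687.

\bibitem[GW25]{GW25} X.~Geng and S.~Wang. Hitting probabilities for hypoelliptic
differential equations driven by fractional Brownian motion. arXiv:2512.07202, 2025.

\bibitem[H\"or67]{Hor67} L.~H\"ormander. Hypoelliptic second order differential
equations. \emph{Acta Math.} 119 (1967), 147--171.

\bibitem[HP13]{HP13} M.~Hairer and N.~S.~Pillai. Regularity of laws and ergodicity of
hypoelliptic SDEs driven by rough paths. \emph{Ann. Probab.} 41 (2013), 2544--2598.

\bibitem[IM65]{IM65} K.~It\^o and H.~P.~McKean. \emph{Diffusion Processes and their
Sample Paths}. Springer, 1965.

\bibitem[Kak44]{Kak44} S.~Kakutani. Two-dimensional Brownian motion and harmonic
functions. \emph{Proc. Imp. Acad. Tokyo} 20 (1944), 706--714.

\bibitem[Lyo92]{Lyo92} R.~Lyons. Random walks, capacity and percolation on trees.
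\emph{Ann. Probab.} 20 (1992), 2043--2088.

\bibitem[NS87]{NS87} P.~Negrini and V.~Scornazzani. Wiener criterion for a class of
degenerate elliptic operators. \emph{J. Differential Equations} 66 (1987), 151--164.

\bibitem[NSW85]{NSW85} A.~Nagel, E.~M.~Stein and S.~Wainger. Balls and metrics defined
by vector fields I: basic properties. \emph{Acta Math.} 155 (1985), 103--147.

\bibitem[PP95]{PP95} R.~Pemantle and Y.~Peres. Galton--Watson trees with the same mean
have the same polar sets. \emph{Ann. Probab.} 23 (1995), 1102--1124.

\bibitem[Rif14]{Rif14} L.~Rifford. \emph{Sub-Riemannian Geometry and Optimal
Transport}. Springer, 2014.

\bibitem[SC84]{SC84} A.~S\'anchez-Calle. Fundamental solutions and geometry of the sum
of squares of vector fields. \emph{Invent. Math.} 78 (1984), 143--160.

\bibitem[Str11]{Str11} B.~Street. Multi-parameter Carnot--Carath\'eodory balls and the
theorem of Frobenius. \emph{Rev. Mat. Iberoam.} 27 (2011), 645--732.

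\bibitem[SV17]{SV17} T.~Sottinen and L.~Viitasaari. Prediction law of fractional
Brownian motion. \emph{Statist. Probab. Lett.} 129 (2017), 155--166.

\bibitem[Wie24]{Wie24} N.~Wiener. The Dirichlet problem. \emph{J. Math. and Phys.} 3
(1924), 127--146.

\bibitem[Xia99]{Xia99} Y.~Xiao. Hitting probabilities and polar sets for fractional
Brownian motion. \emph{Stochastics Stochastics Rep.} 66 (1999), 121--151.

\end{thebibliography}

\end{document}
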